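\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cg}{cov.gon}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Proj}{\mathbf{P}}
\newcommand{\Hg}{\mathfrak{H}_g}
\newcommand{\Ag}{\mathcal{A}_g}
\newcommand{\Mg}{\mathcal{M}_g}
\newcommand{\sO}{\mathcal{O}}

\title[Covering gonality of Hodge generic subvarieties]
{The covering gonality of Hodge generic subvarieties of moduli spaces
of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
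  Let $Z$ be a $k$-dimensional Hodge generic subvariety of a moduli
  space of complex abelian varieties of dimension $g$. We show that if
  $k\ge192g$, then the covering gonality of $Z$ is greater than
  $(k/13g)^2$. The polarization is arbitrary and no level structure is
  needed. As an application, a Hodge generic abelian variety over a
  degree-$d$ extension of a rational function field has $O(g\sqrt d)$
  moduli.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The covering gonality of a variety measures how far it is from being
uniruled. It is the least gonality of a curve through a very general
point. Bastianelli, De Poi, Ein, Lazarsfeld and Ullery
\cite[Problem 4.4]{BDELU} raised the problem of estimating invariants
of this kind for moduli spaces. For curves, Farkas \cite{Farkas} has
recently proved a linear lower bound on the covering genus of $\Mg$,
and of all its subvarieties of codimension at most $(g-1)/1250$.

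For abelian varieties, $\Ag$ is of general type when $g\ge7$
\cite{Tai}, \cite{Mumford}. Weissauer \cite{Weissauer} proved the same
for its subvarieties of codimension at most $g-13$, a result refined by
Cadorel \cite{Cadorel}. These theorems show that the covering gonality
is at least $2$, in a range where the \emph{codimension} is linear in
$g$. Large lower bounds for all subvarieties are known after adding a
sufficiently high level structure \cite{Brunebarbe}. Without level
structure some hypothesis is necessary, because the locus of products
$\mathcal{A}_1\times\mathcal{A}_{g-1}$ is uniruled.

In this paper we treat the subvarieties that are Hodge generic, that
is, contained in no proper Shimura subvariety. We bound their covering
gonality from below as soon as their \emph{dimension} exceeds a fixed
multiple of $g$, and the bound is quadratic in the ratio of the
dimension to $g$. A threshold linear in $g$ cannot be avoided. We do
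not claim that the exponent $2$ or the constants are optimal.

The proof computes the degree of a degeneracy divisor. Suppose that $Z$
is covered by curves $B$ with maps $B\to\Proj^1$ of degree $d$. Two
points of a fiber give two Hodge bundles $E_1$ and $E_2$. For
$r$-dimensional subspaces $F_i\subset E_i$, we restrict the two
Kodaira-Spencer maps to
\[
  F_1\cdot E_1\oplus F_2\cdot E_2\subset\Sym^2E_1\oplus\Sym^2E_2 .
\]
When $2rg\le\dim Z$, the Ax-Schanuel theorem shows that the resulting
map is generically injective. Where the two points come together, it
acquires the kernel $F_1\cdot F_2$, of dimension $r^2$. Summing over
pairs of points and comparing degrees forces $d>r^2/40$.

Several ingredients have earlier sources. Bounding gonality by
comparing the fiber product $B\times_{\Proj^1}B$ with the diagonal is
an idea found in Hwang-To \cite{HT} and Bakker-Tsimerman \cite{BT}. The
use of constituents of $\wedge^N\Sym^2E$ goes back to Weissauer
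\cite{Weissauer}, and the eigenvalue estimates at orbifold points are
in the manner of Tai \cite{Tai}. Related applications of Ax-Schanuel to
Hodge generic families appear in \cite{ACZ} and \cite{GMST}.

Section~\ref{sec:statement} contains the theorem and the results we
quote, and Section~\ref{sec:applications} gives two consequences. In
Section~\ref{sec:families} we state five lemmas on covering families
and deduce the theorem from them. The lemmas are proved in
Section~\ref{sec:proofs}. We work over $\C$.

\section{Statement of Theorem}
\label{sec:statement}

\subsection{Siegel Modular Varieties}

Let $\Hg$ be the Siegel upper half space, let
$G=\mathrm{PGSp}_{2g}$, and let $G(\Q)^+\subset G(\Q)$ be the subgroup
preserving $\Hg$. For an arithmetic subgroup $\Gamma\subset G(\Q)^+$,
the quotient $X_\Gamma=\Gamma\backslash\Hg$ is a quasi-projective
variety. The coarse moduli spaces of $g$-dimensional abelian varieties
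with a polarization of given type are of this form.

\begin{defn}
  A point of $\Hg$ or $X_\Gamma$ is \emph{Hodge generic} if its
  Mumford-Tate group is $\mathrm{GSp}_{2g}$. An irreducible subvariety
  of $X_\Gamma$ is \emph{Hodge generic} if its very general point is.
  A \emph{Hecke orbit} is the image in $X_\Gamma$ of an orbit of
  $G(\Q)^+$.
\end{defn}

A Hodge generic point of $\Hg$ has trivial stabilizer in $G(\Q)^+$.

\subsection{Two Known Results}

We use the following case of the Ax-Schanuel theorem, obtained by
applying the cited statement to $S\times W$. An algebraic subvariety of
$\Hg^2$ means a component of the intersection of $\Hg^2$ with an
algebraic subvariety of its compact dual.

\begin{thm}[{\cite[Theorem 1.1]{MPT}}]
  \label{thm:AS}
  Let $\Gamma$ be torsion-free, and let $q\colon\Hg^2\to X_\Gamma^2$ be
  the quotient map. Let $S\subset\Hg^2$ and $W\subset X_\Gamma^2$ be
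  irreducible algebraic subvarieties. If an analytic component of
  $S\cap q^{-1}(W)$ has dimension greater than
  $\dim W-\operatorname{codim}S$, then its image lies in a proper
  weakly special subvariety of $X_\Gamma^2$.
\end{thm}

For a positive definite matrix $Q$, let $\min Q$ be its minimum on
non-zero integer vectors.

\begin{thm}[\cite{Weissauer}; see also \cite{Hulek}]
  \label{thm:forms}
  For every $\tau_0\in\mathfrak{H}_n$ and $\epsilon>0$ there is a cusp
  form $\sum a(Q)e^{2\pi i\tr(Q\tau)}$ for $\Sp_{2n}(\Z)$, of some
  weight $w>0$, which does not vanish at $\tau_0$ and satisfies
  $\min Q\ge w/(12+\epsilon)$ whenever $a(Q)\ne0$.
\end{thm}

\subsection{A Gonality Bound}

Write $\cg(Z)$ for the least $d$ such that $Z$ is dominated by a family
of irreducible curves of gonality $d$ whose general member is not
contracted.

\begin{thm}
  \label{main}
  Let $\Gamma\subset G(\Q)^+$ be any arithmetic subgroup, and let
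  $Z\subset X_\Gamma$ be a Hodge generic subvariety of dimension
  $k\ge192g$. Then
  \[
    \cg(Z)>\frac1{40}\left\lfloor\frac{k}{2g}\right\rfloor^2
    >\left(\frac{k}{13g}\right)^2 .
  \]
\end{thm}

\section{Applications}
\label{sec:applications}

\subsection{Other Measures of Irrationality}

\begin{cor}
  Let $Z$ be as in Theorem~\ref{main}. Every dominant rational map
  $Z\dashrightarrow\Proj^k$ has degree greater than $(k/13g)^2$. Every
  curve through a very general point of $Z$ has geometric genus greater
  than $2(k/13g)^2-3$.
\end{cor}

\begin{proof}
  For the first statement, take preimages of lines. For the second, a
  curve of genus $h$ has gonality at most $(h+3)/2$.
\end{proof}

\begin{rmk}
  These invariants therefore tend to infinity along any sequence of
  Hodge generic subvarieties with $k/g\to\infty$. It is not enough to
  assume $k\to\infty$, since the hyperelliptic Jacobians form a
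  unirational Hodge generic subvariety of dimension $2g-1$.
\end{rmk}

\subsection{Abelian Varieties over Function Fields}

\begin{cor}
  Let $K$ be an extension of degree $d$ of $\C(t_1,\dotsc,t_n)$, and
  let $A$ be a polarized abelian variety of dimension $g$ over $K$.
  Suppose that the closure $Z$ of the image of its moduli map is Hodge
  generic. Then
  \[
    \dim Z<\max\bigl(192,\,13\sqrt d\,\bigr)\,g .
  \]
\end{cor}

\begin{proof}
  We may assume $\dim Z>0$. The moduli map is then non-constant on a
  component of the preimage of a general line in $\Proj^n$. These
  components have gonality at most $d$ and dominate $Z$. Hence
  $\cg(Z)\le d$, and Theorem~\ref{main} applies.
\end{proof}

\section{Covering Families of Curves}
\label{sec:families}

From now on $192g\le k\le g(g+1)/2$, and
\[
  r=\lfloor k/2g\rfloor,\qquad N=rg-\binom r2 .
\]
Thus $r\ge96$, $2r\le g$, and $2N\le k$. If $F$ is an $r$-dimensional
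subspace of a $g$-dimensional space $E$, then
$F\cdot E\subset\Sym^2E$ is an extension of $F\otimes E/F$ by
$\Sym^2F$. It has dimension $N$, and
\begin{equation}
  \label{eq:det}
  \det(F\cdot E)=(\det F)^{g+1-r}\otimes(\det E)^r .
\end{equation}

\subsection{Definitions of Families}

\begin{defn}
  A \emph{family of degree $d$} consists of
  \begin{enumerate}
  \item a smooth projective family of connected curves $Y\to T$, with
    $T$ smooth and irreducible of dimension $k-1$;
  \item a finite $T$-morphism $f\colon Y\to P=\Proj^1\times T$ of
    degree $d$;
  \item a rational map $\varphi\colon Y\dashrightarrow X_\Gamma$, for
    some $\Gamma$, generically finite onto a Hodge generic subvariety.
  \end{enumerate}
  It is \emph{separated} if $\varphi$ sends the points of a very
  general fiber of $f$ to $d$ distinct Hecke orbits.
\end{defn}

We will freely shrink $T$ and replace it by \'etale covers.

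\begin{lemma}
  \label{lem:separated}
  If there is a family of degree $d$, then there is a separated family
  of degree $d'$ with $2\le d'\le\max(d,2)$.
\end{lemma}

Fix a separated family of degree $d\ge2$. Choose a dense open
$U\subset P$ over which $f$ is \'etale and such that $\varphi$ maps
$Y_U=f^{-1}(U)$ to points with trivial stabilizer. This gives a
monodromy representation $\pi_1(Y_U)\to\Gamma$. The principal
congruence subgroup $\Gamma(3)\subset\Sp_{2g}(\Z)$ embeds in $G(\Q)^+$.
Choose a finite \'etale Galois cover $V_U\to U$ that factors through
$Y_U$ and has monodromy in $\Gamma(3)$, and let $V$ be the
normalization of $P$ in $V_U$.

After changing $T$ and passing to a component of $V$, we may assume
that $P\setminus U$ consists of $b$ disjoint sections and that $V\to T$
is smooth with connected fibers. Write
\[
  P=V/\Pi,\qquad Y=V/H,\qquad [\Pi:H]=d,
\]
and let $D=V\setminus V_U$. The principally polarized abelian scheme
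over $V_U$ has unipotent local monodromy along $D$. Its Hodge bundle
has a canonical extension $E$ to $V$, with a Kodaira-Spencer map
\[
  \theta\colon\Sym^2E\to\Omega^1_V(\log D)
\]
\cite{Schmid}, \cite{FC}.

Let $C\to B\to\Proj^1$ be the fibers of $V\to Y\to P$ over a general
point of $T$. The bundle $E|_C$ is nef \cite{Griffiths}, \cite{Fujita}.
Its degree $\lambda$ is positive, since the moduli map is non-constant
on $C$.

\begin{defn}
  A point $y\in B\setminus Y_U$ is \emph{regular} if its local
  monodromy in $G$ is trivial, a \emph{cusp} if the monodromy is
  unipotent and non-trivial, and \emph{twisted} otherwise. Let $m_y$ be
  the ramification index of $f$ at $y$. Let $s$ be the number of cusps,
  and put $R=\sum_y(m_y-1)$.

  For $x\in C\cap D$ lying over $y$, let $I_x\subset\Pi$ be the
  stabilizer of $x$, and put $e_x=|I_x|$ and $m_x=m_y$. Put $a_x=0$ if
  $y$ is a cusp, and $a_x=1/m_x$ otherwise.
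\end{defn}

\begin{lemma}
  \label{lem:cusps}
  We have $|H|\,s\le96\lambda$.
\end{lemma}

\subsection{A Degeneracy Divisor}

Fix $\gamma\in\Pi\setminus H$. Put $(E_1,\theta_1)=(E,\theta)$ and
$(E_2,\theta_2)=\gamma^*(E,\theta)$. Let $F_1$ and $F_2$ be the
tautological subbundles on $\Gr(r,E_1)\times_V\Gr(r,E_2)$.

\begin{lemma}
  \label{lem:injective}
  The map
  \[
    \theta_1+\theta_2\colon F_1\cdot E_1\oplus F_2\cdot E_2
    \to\Omega^1_V(\log D)
  \]
  is injective at a general point.
\end{lemma}

Let $\Theta$ be the $2N$-th exterior power of this map, restricted to
the part of the Grassmann bundle over $C$. From
\[
  0\to\sO_C^{k-1}\to\Omega^1_V(\log D)|_C\to\omega_C(D)\to0
\]
we obtain
\begin{equation}
  \label{eq:wedge}
  0\to\wedge^{2N}\sO_C^{k-1}\to\Omega^{2N}_V(\log D)|_C\to
  \omega_C(D)\otimes\wedge^{2N-1}\sO_C^{k-1}\to0 .
\end{equation}
Let $\overline\Theta$ be the image of $\Theta$ in the last term, and
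let $v_x(\gamma)$ be its order of vanishing along the fiber over
$x\in C\cap D$.

\begin{lemma}
  \label{lem:degree}
  The map $\overline\Theta$ is non-zero, and
  \[
    \sum_xv_x(\gamma)\le|\Pi|(b-2)-2r\lambda .
  \]
\end{lemma}

\subsection{Orders of Vanishing}

Call $x$ a \emph{coincidence} for $\gamma$ if $x$ and $\gamma x$ have
the same image in $B$. This means that $\gamma\in HI_x$, and it implies
$m_x\ge2$.

\begin{lemma}
  \label{lem:orders}
  Let $x\in C\cap D$.
  \begin{enumerate}
  \item We have $v_x(\gamma)\ge e_x\min(a_x,a_{\gamma x})$.
  \item If $x$ is a coincidence, then
    $v_x(\gamma)\ge\dfrac{r^2}{20}\cdot\dfrac{e_x}{m_x}$.
  \end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
  Take a covering family of curves that computes $\cg(Z)$. Cut its base
  down to dimension $k-1$, and make a base change so that the gonal
  maps are defined over the base. This gives a family of degree
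  $\cg(Z)$. Since $r^2/40>2$, Lemma~\ref{lem:separated} reduces us to
  proving $d>r^2/40$ for a separated family of degree $d\ge2$.

  The sum of $e_x$ over the points above $y$ is $|H|m_y$. Therefore
  \[
    \sum_xe_x=|\Pi|\,b,\qquad\sum_xe_x(1-a_x)=|H|(R+s).
  \]
  We have $\min(a_x,a_{\gamma x})\ge a_x+a_{\gamma x}-1$, and at a
  coincidence the right side is at most $0$. Let $c(\gamma)$ be the sum
  of $e_x/m_x$ over the coincidences for $\gamma$. Since
  $e_{\gamma x}=e_x$, Lemma~\ref{lem:orders} gives
  \[
    \sum_xv_x(\gamma)\ge|\Pi|\,b-2|H|(R+s)+\frac{r^2}{20}c(\gamma).
  \]
  By Lemmas~\ref{lem:degree} and \ref{lem:cusps}, and because $r\ge96$,
  \[
    \frac{r^2}{20}c(\gamma)\le2|H|(R+s)-2|\Pi|-2r\lambda
    \le2|H|(R-d).
  \]

  Now sum over representatives of the $d-1$ cosets $H\gamma\ne H$. A
  given $x$ is a coincidence for exactly $m_x-1$ of them, so
  \[
    \sum_\gamma c(\gamma)=\sum_x(m_x-1)\frac{e_x}{m_x}=|H|R .
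  \]
  We conclude that
  \[
    \frac{r^2}{20}R\le2(d-1)(R-d).
  \]
  As $B$ is connected and $d\ge2$, we have $R>0$. Hence $d-1>r^2/40$.
  The second inequality of the theorem follows from
  $r\ge\frac{96}{97}\cdot\frac k{2g}$.
\end{proof}

\section{Proofs of Lemmas}
\label{sec:proofs}

\begin{proof}[Proof of Lemma \ref{lem:separated}]
  Choose $U$ as above. There are countably many Hecke correspondences
  in $X_\Gamma^2$. So each component of $Y_U\times_UY_U$ either maps
  into one of them, or its very general point maps into none. The
  components of the first kind form an equivalence relation, as one
  sees on a very general fiber. They define a factorization
  $Y_U\to Y'_U\to U$ into finite \'etale covers.

  Let $\tau\colon\widetilde U\to\Hg$ be a lift of $\varphi$ to the
  common universal cover, and let $\delta\in\pi_1(Y'_U)$. The values of
  $\tau\circ\delta$ and $\tau$ are everywhere equivalent under
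  $G(\Q)^+$. By countability and analytic continuation,
  $\tau\circ\delta=\rho(\delta)\tau$ for some
  $\rho(\delta)\in G(\Q)^+$. This element is unique by Hodge
  genericity, so $\rho$ is a homomorphism. It sends a subgroup of
  finite index into $\Gamma$, and hence preserves a lattice in
  $\operatorname{Lie}G$. The stabilizer $\Gamma'\subset G(\Q)^+$ of
  this lattice is arithmetic.

  Thus $\tau$ descends to a map $Y'_U\to X_{\Gamma'}$. It is algebraic,
  because on a finite \'etale cover it factors through a lift of
  $\varphi$ to $X_{\Gamma\cap\Gamma'}$. It is generically finite with
  Hodge generic image, because it has the same lift $\tau$. Normalizing
  $P$ in $Y'_U$ and shrinking $T$ gives a separated family of degree at
  most $d$.

  Suppose that this degree is $1$. Hecke orbits are countable, so a
  general fiber $\Proj^1\times\{t\}$ contains two points mapping to
  different Hecke orbits. Compose with a double cover
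  $\Proj^1\to\Proj^1$ that identifies them. The non-diagonal component
  of the new fiber product maps into no Hecke correspondence, so the
  new family is separated.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cusps}]
  The similitude character $G(\Q)^+\to\Q^\times/\Q^{\times2}$ has
  kernel $\Sp_{2g}(\Q)/\{\pm1\}$. It has finite image on the monodromy
  group of $B\cap Y_U$, and it is trivial on unipotent elements. It
  therefore defines a cover $B_1\to B$, say of degree $n$, which is
  unramified over the cusps.

  Remove from $B_1$ the points outside $Y_U$ and one further point. The
  fundamental group is then free on a set containing loops around the
  $ns$ points above the cusps. We may therefore lift the monodromy to
  $\Sp_{2g}(\Q)$ so that these loops act unipotently. The lift has a
  subgroup of finite index in $\Sp_{2g}(\Z)$, so it preserves a
  lattice. We obtain a polarized abelian scheme $A$ with semistable bad
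  reduction at these $ns$ points. By Zarhin's trick \cite{Zarhin},
  $(A\times A^\vee)^4$ has a principal polarization. The stable degree
  of its Hodge bundle on $B_1$ is $8n\lambda/|H|$.

  Take a form as in Theorem~\ref{thm:forms} that does not vanish
  identically on this family. Near each of the $ns$ points, the period
  matrix is $\frac{\log z}{2\pi i}L$ plus a holomorphic matrix. In a
  suitable basis $L=L_0\oplus0$, with $L_0$ integral and positive
  definite of some size $j\ge1$. If $Q_0$ is the corresponding block of
  $Q$, the arithmetic-geometric mean inequality and Minkowski's theorem
  give
  \[
    \tr(QL)\ge j(\det Q_0\det L_0)^{1/j}\ge j(\det Q_0)^{1/j}
    \ge\min Q .
  \]
  So the form vanishes to order at least $w/(12+\epsilon)$ at each of
  these points. Comparing degrees gives
  $ns\le(12+\epsilon)\,8n\lambda/|H|$. Now let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:injective}]
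  Choose a small ball $\Delta\subset V_U$ on which the period maps
  $\tau_1,\tau_2$ of $E_1,E_2$ are both embeddings. Let $v\in\Delta$ be
  very general. The image in $G\times G$ of the Mumford-Tate group of
  $(\tau_1(v),\tau_2(v))$ surjects onto both factors. By Goursat's
  lemma it is $G\times G$ or the graph of an automorphism of $G$ over
  $\Q$. Every such automorphism is conjugation by an element of
  $G(\Q)$, so the second case contradicts separatedness. It follows
  that the proper weakly special subvarieties through this point are
  the point itself and the fibers of the two projections
  \cite[Section 4]{Moonen}. None of these contains the image of a
  positive-dimensional germ in $\Delta$.

  Trivialize both local systems on $\Delta$, so that each $E_{i,v}$ is
  a Lagrangian subspace of $\C^{2g}$. Let $\mathcal I$ be the
  Grassmannian of isotropic $r$-planes in $\C^{2g}$, which has
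  dimension $r(g-r)+N$. Consider
  \[
    \Gr(r,E_1)\times_\Delta\Gr(r,E_2)\to\mathcal I\times\mathcal I,
    \qquad(v,F_1,F_2)\mapsto(F_1,F_2).
  \]
  Suppose that this map is nowhere submersive. Choose a point where its
  rank is maximal and $v$ is very general. The fiber through this point
  is a germ in $\Delta$ of dimension greater than $k-2N\ge0$. It maps
  into the algebraic subvariety of $\Hg^2$ consisting of pairs of
  Lagrangians that contain $F_1$ and $F_2$, and this subvariety has
  codimension $2N$. Apply Theorem~\ref{thm:AS}, with $W$ the closure of
  the image of $V_U$ in $X_{\Gamma(3)}^2$. The germ maps into a proper
  weakly special subvariety, which is a contradiction.

  So the map is submersive somewhere. Dividing by the directions
  $\operatorname{Hom}(F_i,E_i/F_i)$, we find that
  \[
    T_vV\to(F_1\cdot E_1)^\vee\oplus(F_2\cdot E_2)^\vee
  \]
  is surjective there. This is the transpose of $\theta_1+\theta_2$,
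  and injectivity is a Zariski open condition.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:degree}]
  Let $A$ be a line bundle on $C$. We claim that if there is a non-zero
  map from $\det(F_1\cdot E_1)\otimes\det(F_2\cdot E_2)$ to the
  pull-back of $A$, then
  \begin{equation}
    \label{eq:positive}
    \deg A\ge2r\lambda .
  \end{equation}
  Put $l=r(g+1-r)$. The direct image of $(\det F_i^\vee)^{g+1-r}$ is a
  Schur functor of $E_i^\vee$, and so a direct summand of
  $(E_i^\vee)^{\otimes l}$. By \eqref{eq:det} we get a non-zero map
  \[
    E_1^{\otimes l}\otimes E_2^{\otimes l}\to
    A\otimes(\det E_1\otimes\det E_2)^{-r}
  \]
  on $C$. Its source is nef, which proves the claim.

  Since $C$ is a general fiber, $\Theta\ne0$ by
  Lemma~\ref{lem:injective}. If $\overline\Theta$ were zero, then by
  \eqref{eq:wedge} some component of $\Theta$ would contradict
  \eqref{eq:positive} with $A=\sO_C$. So $\overline\Theta$ has a
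  non-zero component, and \eqref{eq:positive} applies to
  $A=\omega_C(D-\sum v_x(\gamma)x)$. Finally,
  $\deg\omega_C(D)=|\Pi|(b-2)$.
\end{proof}

The proof of Lemma~\ref{lem:orders} needs an estimate from linear
algebra. Let $E$ be a vector space with basis $\xi_1,\dotsc,\xi_g$, and
let $\alpha_1,\dotsc,\alpha_g$ be real numbers. Give the monomial
$\xi_i\xi_j$ the \emph{weight} $w_{ij}\in[0,1)$ congruent to
$\alpha_i+\alpha_j$ modulo $1$. Let $u_i=\|\alpha_i\|$ be the distance
from $\alpha_i$ to $\Z$, and order the basis so that
$u_1\le\dotsb\le u_g$. For $F\subset E$ of dimension $r$, expand a
generator of $\wedge^N(F\cdot E)$ in wedges of monomials. Let $w(F)$ be
the least total weight of a wedge that occurs.

\begin{lemma}
  \label{lem:weights}
  For general $F$ and every integer $0\le h<r/2$,
  \begin{align}
    w(F)&\ge(u_{g-h}-u_{h+1})\sum_{i=1}^{h+1}(r-i),\label{eq:cut}\\
    w(F)&\ge\min(2u_{h+1},\,1-2u_{g-h})\binom{r-2h+1}2 .\label{eq:sign}
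  \end{align}
\end{lemma}

\begin{proof}
  If $F\cdot E$ meets the span of a set of monomials in dimension at
  least $j$, then every wedge that occurs contains at least $j$
  monomials from that set.

  For $u_{h+1}<u<u_{g-h}$, split the basis according to whether
  $u_i<u$. This gives $E=E'\oplus E''$, labeled so that
  $\dim E'\ge g/2\ge r$. Put $q=\min(r,\dim E'')\ge h+1$. A general $F$
  has a basis $p_i=p_i'+p_i''$ in which the $p_i'$ are independent,
  $p_1'',\dotsc,p_q''$ are independent, and the other $p_i''$ vanish.
  The elements
  \[
    p_jp_i''-p_ip_j''=p_j'p_i''-p_i'p_j''\qquad(i\le q,\ i<j\le r)
  \]
  are independent and lie in $(F\cdot E)\cap(E'\cdot E'')$. So every
  wedge that occurs has at least $\sum_{i\le h+1}(r-i)$ monomials whose
  two indices are separated by $u$. Since
  $w_{ij}\ge\|\alpha_i+\alpha_j\|\ge|u_i-u_j|$, integrating over $u$
  gives \eqref{eq:cut}.

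  For \eqref{eq:sign} we may assume that the minimum is positive. Take
  $\alpha_i\in(-\frac12,\frac12)$ for $h<i\le g-h$, and let $E^+$ and
  $E^-$ be spanned by those $\xi_i$ in this range with $\alpha_i>0$ and
  $\alpha_i<0$. Every monomial in $\Sym^2E^+\oplus\Sym^2E^-$ has weight
  at least the stated minimum. The space $F_0=F\cap(E^+\oplus E^-)$ has
  dimension $r-2h$ and projects injectively to the larger summand. For
  $p\in F_0$, the elements
  \[
    p\,(p^+-p^-)=(p^+)^2-(p^-)^2
  \]
  lie in $F\cdot E$ and in $\Sym^2E^+\oplus\Sym^2E^-$. They span a
  space of dimension $\binom{r-2h+1}2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:orders}]
  We first put $\theta$ in a normal form near $x$. Write $e=e_x$ and
  $m=m_x$, and let $y$ be the image of $x$ in $B$. Choose a local
  equation $t$ for $D$ on which $I_x$ acts by roots of unity. Together
  with coordinates on $T$, the functions $t$, $z=t^{e/m}$ and $t^e$
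  give coordinates on $V$, $Y$ and $P$.

  Let $M\in\Sp_{2g}(\R)$ lift the local monodromy at $y$. Then $M$
  lifts the generator $t\mapsto\exp(2\pi im/e)t$ of $I_x\cap H$ to the
  real variation of Hodge structure near $x$, and hence to its
  canonical extension. The $(e/m)$-th power of this lift is $\pm1$. So
  $E$ has a local frame of eigensections $\xi_1,\dotsc,\xi_g$, whose
  eigenvalues $\exp(2\pi i\alpha_j)$ are roots of unity. As $E_x$ is
  Lagrangian, the eigenvalues of $M$ are $\exp(\pm2\pi i\alpha_j)$. The
  map $\theta$ is equivariant, and $\Omega^1_V(\log D)$ has an
  invariant frame. Therefore
  \begin{equation}
    \label{eq:normal}
    \theta(\xi_i\xi_j)=z^{w_{ij}}\theta_{ij},
  \end{equation}
  where $\theta_{ij}$ is a logarithmic form on $Y$ near $y$.

  Use this frame to trivialize the Grassmann bundle. It is enough to
  bound orders of vanishing for general constant $F_1$ and $F_2$. By
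  \eqref{eq:normal}, the map $\wedge^N\theta$ on $\det(F\cdot E)$
  vanishes to order at least $w(F)$ in $z$.

  \smallskip
  \emph{Proof of (1).} There is nothing to prove if $x$ or $\gamma x$
  lies over a cusp. If $y$ is regular, the period map extends
  holomorphically across $z=0$. The forms $\theta(\xi_i\xi_j)$ are then
  holomorphic on $Y$, so their images in $\omega_C(D)$ vanish to order
  at least $e/m$ in $t$. Each term of $\overline\Theta$ has as a factor
  the image of one of the $2N$ forms in $\omega_C(D)$. This proves (1)
  when both points are regular.

  By symmetry, it remains to show that $w(F)\ge1$ when $y$ is twisted.
  The adjoint action of $M$ is rational. Its eigenvalues
  $\exp(2\pi i(\pm\alpha_i\pm\alpha_j))$ are roots of unity, not all
  equal to $1$. The primitive roots of unity of any order at least $2$
  have mean real part at most $1/2$. Hence
  $\|\alpha_i\pm\alpha_j\|\ge1/6$ for some $i,j$. Since
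  \[
    \|\alpha_i\pm\alpha_j\|\le\min(u_i+u_j,\,1-u_i-u_j),
  \]
  we get $2u_g\ge1/6$ and $1-2u_1\ge1/6$. So either
  $u_g-u_1\ge1/18$ or $\min(2u_1,1-2u_g)\ge1/18$.
  Lemma~\ref{lem:weights} with $h=0$ gives $w(F)\ge(r-1)/18\ge1$.

  \smallskip
  \emph{Proof of (2).} We show that $\Theta$ vanishes to order at least
  $r^2/20$ in $z$. Elements of $H$ preserve $(E,\theta)$ up to local
  isomorphism, so we may assume $\gamma\in I_x$. Then $\gamma$
  multiplies $t$ by a root of unity, and
  $\gamma^*\theta_{ij}\equiv\theta_{ij}$ modulo $z$. Identify $E_2$
  with $E_1$ by the frames $\gamma^*\xi_i$ and $\xi_i$. By
  \eqref{eq:normal} there is a real number $c$ such that
  \begin{equation}
    \label{eq:compare}
    \theta_2(\xi_i\xi_j)\equiv
    \exp(2\pi ic\,w_{ij})\,\theta_1(\xi_i\xi_j)\pmod z .
  \end{equation}
  Put $h=\lfloor r/4\rfloor$.

  Suppose first that $u_{h+1}\le1/4\le u_{g-h}$. If
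  $u_{g-h}-u_{h+1}\ge1/8$, then \eqref{eq:cut} gives
  \[
    w(F)\ge\frac18\cdot\frac r4\Bigl(\frac{7r}8-1\Bigr)
    \ge\frac{r^2}{40}.
  \]
  Otherwise the minimum in \eqref{eq:sign} exceeds $1/4$, and
  $w(F)\ge r^2/32$. The same weights govern $\theta_1$ and $\theta_2$,
  so $\Theta$ vanishes to order at least $w(F_1)+w(F_2)\ge r^2/20$.

  In the remaining case $u_{g-h}<1/4$ or $u_{h+1}>1/4$. Adding $1/2$ to
  every $\alpha_i$ leaves the weights unchanged and, after reordering,
  interchanges these possibilities. So we may assume
  $|\alpha_i|<1/4$ for $i\le g-h$. Let $E'$ be the span of these
  $\xi_i$, and define $S$ on $E'$ by
  $S\xi_j=\exp(2\pi ic\,\alpha_j)\xi_j$. For a monomial in $\Sym^2E'$,
  either $w_{ij}=\alpha_i+\alpha_j$ or $w_{ij}>1/2$. By
  \eqref{eq:normal} and \eqref{eq:compare}, the map
  \[
    \theta_2-\theta_1\circ\Sym^2S
  \]
  therefore vanishes on $\Sym^2E'$ to order at least $1/2$ in $z$.

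  Put $F_i'=F_i\cap E'$. These spaces have dimension $r-h$, and
  $F_1'\cap SF_2'=0$ because they are general and $2r\le g$. The
  elements
  \[
    \bigl(p_1\cdot Sp_2,\ -p_2\cdot S^{-1}p_1\bigr),\qquad p_i\in F_i',
  \]
  thus span a subspace of $F_1\cdot E_1\oplus F_2\cdot E_2$ of
  dimension $(r-h)^2$. On this subspace $\theta_1+\theta_2$ vanishes to
  order at least $1/2$. Hence $\Theta$ vanishes to order at least
  $(r-h)^2/2\ge9r^2/32>r^2/20$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACZ} Y.~Andr\'e, P.~Corvaja, and U.~Zannier, \emph{The Betti
map associated to a section of an abelian scheme}, with an appendix by
Z.~Gao, Invent. Math. \textbf{222} (2020).

\bibitem{BT} B.~Bakker and J.~Tsimerman, \emph{The geometric torsion
conjecture for abelian varieties with real multiplication},
J. Differential Geom. \textbf{109} (2018).

\bibitem{BDELU} F.~Bastianelli, P.~De Poi, L.~Ein, R.~Lazarsfeld, and
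B.~Ullery, \emph{Measures of irrationality for hypersurfaces of large
degree}, Compos. Math. \textbf{153} (2017).

\bibitem{Brunebarbe} Y.~Brunebarbe, \emph{Increasing hyperbolicity of
varieties supporting a variation of Hodge structures with level
structures}, preprint, 2020.

\bibitem{Cadorel} B.~Cadorel, \emph{Subvarieties of quotients of
bounded symmetric domains}, Math. Ann. \textbf{384} (2022).

\bibitem{FC} G.~Faltings and C.-L.~Chai, \emph{Degeneration of abelian
varieties}, Springer, 1990.

\bibitem{Farkas} G.~Farkas, \emph{The covering genus of the moduli
space of curves}, arXiv:2612.11623.

\bibitem{Fujita} T.~Fujita, \emph{On K\"ahler fiber spaces over
curves}, J. Math. Soc. Japan \textbf{30} (1978).

\bibitem{Griffiths} P.~Griffiths, \emph{Periods of integrals on
algebraic manifolds, III}, Publ. Math. IH\'ES \textbf{38} (1970).

\bibitem{GMST} S.~Grushevsky, G.~Mondello, R.~Salvati Manni, and
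J.~Tsimerman, \emph{Compact subvarieties of the moduli space of complex
abelian varieties}, preprint, 2024.

\bibitem{Hulek} K.~Hulek, \emph{Nef divisors on moduli spaces of
abelian varieties}, Complex analysis and algebraic geometry,
de Gruyter, 2000.

\bibitem{HT} J.-M.~Hwang and W.-K.~To, \emph{Injectivity radius and
gonality of a compact Riemann surface}, Amer. J. Math. \textbf{134}
(2012).

\bibitem{MPT} N.~Mok, J.~Pila, and J.~Tsimerman, \emph{Ax-Schanuel for
Shimura varieties}, Ann. of Math. \textbf{189} (2019).

\bibitem{Moonen} B.~Moonen, \emph{Linearity properties of Shimura
varieties, I}, J. Algebraic Geom. \textbf{7} (1998).

\bibitem{Mumford} D.~Mumford, \emph{On the Kodaira dimension of the
Siegel modular variety}, Lecture Notes in Math. \textbf{997},
Springer, 1983.

\bibitem{Schmid} W.~Schmid, \emph{Variation of Hodge structure: the
singularities of the period mapping}, Invent. Math. \textbf{22} (1973).

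\bibitem{Tai} Y.-S.~Tai, \emph{On the Kodaira dimension of the moduli
space of abelian varieties}, Invent. Math. \textbf{68} (1982).

\bibitem{Weissauer} R.~Weissauer, \emph{Untervariet\"aten der
Siegelschen Modulmannigfaltigkeiten von allgemeinem Typ}, Math. Ann.
\textbf{275} (1986).

\bibitem{Zarhin} Yu.~G.~Zarhin, \emph{A finiteness theorem for
unpolarized abelian varieties over number fields with prescribed places
of bad reduction}, Invent. Math. \textbf{79} (1985).

\end{thebibliography}

\end{document}
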